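# Deterministic Distributed Weighted All-Pairs Shortest Paths in $O(n\log^2 n)$ Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic CONGEST algorithm for exact all-pairs shortest paths (APSP) that runs in $O(n\log^2 n)$ rounds. It works for directed and undirected graphs with arbitrary weights and no negative cycle. The best previous deterministic bound was $\tilde O(n^{4/3})$, and $\Omega(n)$ rounds are necessary. This answers the question of Bernstein and Nanongkai whether their randomized near-linear bound can be achieved deterministically. The main idea is that one well-chosen vertex can learn a subgraph preserving every distance not already found in subproblems of half the size. That vertex can then make all the choices that earlier algorithms made at random.

## 1. Introduction

### 1.1 Model

The input is a directed graph $G=(V,E,w)$ with $n$ vertices, real arc weights and no negative cycle. An undirected edge is treated as two opposite arcs. The communication network is the underlying simple undirected graph $U$, which is connected. We call its edges *links*.

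Vertices have distinct $O(\log n)$-bit identifiers and initially know only their incident arcs. In each synchronous round, a vertex may send $O(1)$ words over each incident link. A word holds an $O(\log n)$-bit integer or a sum of $O(n)$ arc weights. For polynomially bounded integer weights this is the standard CONGEST model. For arbitrary weights it follows the convention of [2, 3, 4, 5] that a distance value fits in a message.

### 1.2 Previous results

In the table, $W$ bounds the arc weights and $\Delta$ bounds the distances.

| Authors | Type | Weights | Rounds |
|---|---|---|---|
| Elkin [9] | randomized | arbitrary, undirected | $\tilde O(n^{5/3})$ |
| Huang, Nanongkai, Saranurak [13] | randomized | polynomial integers | $\tilde O(n^{5/4})$ |
| Bernstein, Nanongkai [5] | randomized | arbitrary | $\tilde O(n)$ |
| Ghaffari, Trygub [11] | randomized | polynomial integers, undirected | $\tilde O(n)$ |
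| Agarwal, Ramachandran, King, Pontecorvi [4] | deterministic | arbitrary | $\tilde O(n^{3/2})$ |
| Agarwal, Ramachandran [2] | deterministic | nonnegative integers | $\tilde O(W^{1/4}n^{5/4})$, $\tilde O(n\Delta^{1/3})$ |
| Agarwal, Ramachandran [3] | deterministic | arbitrary | $\tilde O(n^{4/3})$ |
| **This paper** | **deterministic** | **arbitrary** | $O(n\log^2 n)$ |

Censor-Hillel, Khoury and Paz [7] proved an $\Omega(n)$ lower bound. The existence of a deterministic $\tilde O(n)$-round algorithm is posed as an open problem in [5], [3] and [11]. To our knowledge, the bound of [3] was the best deterministic one, even for undirected graphs with polynomially bounded integer weights.

### 1.3 New result

**Theorem 1.** There is a deterministic CONGEST algorithm that solves exact weighted APSP in $O(n\log^2 n)$ rounds. For every vertex $s$, each vertex $v$ learns:

- the distances from $s$ to $v$ and from $v$ to $s$;
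- the last arc of a shortest $s$–$v$ path and the first arc of a shortest $v$–$s$ path, when these exist.

Local computation takes polynomially many operations, and weights are only added and compared.

The bound is optimal up to a factor $O(\log^2 n)$. It improves the $O(W^{1/4}n^{5/4}\log^{1/2}n)$ bound of [2] for every $W\ge 1$. It is also smaller than the bound given by the randomized analysis of [5], which schedules $n$ executions of congestion $O(\log^2 n)$ at a further logarithmic cost.

Unlike [5], we use links in both directions and send different messages over different links. The model of [2, 3] allows both.

### 1.4 Overview

The algorithm has four steps.

1. **Decompose** (Section 4). Find a leader $r$ and partition the other vertices into connected pieces of size at most $n/2$. Each $v\ne r$ also gets a set $X_v\ni v$ inside its piece. The number of links leaving $X_v$ is at most twice the number of link-disjoint $r$–$v$ paths that $r$ knows.
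2. **Recurse** in all pieces in parallel.
3. **Gather** (Section 5). Each $v$ reports $O(1)$ arcs for every link leaving $X_v$. The reported arcs preserve every distance whose shortest path does not stay in one piece. There may be $\Theta(n^2)$ of them, but they all reach $r$ in $O(n)$ rounds (Section 3).
4. **Distribute** (Section 6). The network solves APSP in the reported subgraph. The leader knows this subgraph, so it can simulate the computation in advance and choose the hitting sets, filtering order and schedule.

The new idea is the reduction in steps 1–3. Step 4 adapts and derandomizes the filtered broadcast of Bernstein and Nanongkai [5]. It also uses path hitting sets [20, 15] and random delays [16, 10].

The decomposition uses Gomory–Hu trees [12] and their centroids, as in sequential cut algorithms such as [1]. It also uses sparse connectivity certificates [17] and matroid upcast [18]. Using edge connectivity as bandwidth is a theme of [6, 8].

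## 2. Preliminaries

Assume $n\ge2$ and put $L=\lceil\log_2 n\rceil$.

**Standard routines.** In $O(n)$ rounds the network can elect a leader, build a BFS tree from any root, count the vertices and rename them $1,\dots,n$. On a rooted tree, $K$ words can be broadcast from the root, or collected at the root, in $O(n+K)$ rounds.

**Lengths.** Give each arc $e$ the *length* $\ell(e)=(w(e),1)$. Lengths are added coordinatewise and compared lexicographically. From now on, "shortest" refers to $\ell$. Every cycle has length greater than $0=(0,0)$, so every shortest walk is a path.

Let $d_G(s,t)$ be the length of a shortest $s$–$t$ path, or $\infty$ if there is none. Its first coordinate is the usual distance. Its second coordinate, $\mathrm{hop}(s,t)$, is the number of arcs on every shortest $s$–$t$ path.

To *solve APSP in $G$* means that each $v$ learns $d_G(s,v)$ and $d_G(v,s)$ for all $s$. Neighbors can then exchange these values in $O(n)$ rounds. This determines the last and first arcs required by Theorem 1.

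**Cuts.** For an undirected graph $H$ on $V$ and a set $A\subseteq V$, let $\delta_H(A)$ be the set of edges with exactly one end in $A$. Put $\partial_H(A)=|\delta_H(A)|$.

Let $\lambda_H(u,v)$ be the minimum size of a cut separating $u$ from $v$. By Menger's theorem, this is the maximum number of edge-disjoint $u$–$v$ paths. With $\lambda_H(v,v)=\infty$, the relation $\lambda_H(u,v)\ge k$ is an equivalence relation.

We use integrality of maximum flows and the following classical facts; see [19].

**(F1) Posimodularity.** For all $A,Y\subseteq V$,
$$\partial_H(A\setminus Y)+\partial_H(Y\setminus A)\le \partial_H(A)+\partial_H(Y).$$

**(F2) Gomory–Hu trees for a terminal set** ([12], [19, §15.4]). For every nonempty $Z\subseteq V$, one can compute in polynomial time a tree $\mathcal T$ on $Z$ and a partition of $V$ into *bags* $B_z\ni z$, one for each $z\in Z$, with the following property. For each edge $zz'$ of $\mathcal T$, the union of the bags in the component of $\mathcal T-zz'$ containing $z$ is one side of a minimum $z$–$z'$ cut of $H$.

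**(F3) Matroid union.** The edge sets of a multigraph that can be partitioned into $q$ forests are the independent sets of a matroid. Independence can be tested in polynomial time.

## 3. Communicating with a leader

**Lemma 2.** Suppose a vertex $r$ knows a family of subtrees of $U$, each containing $r$, such that every link lies in $O(1)$ of them. Then in $O(n)$ rounds all the trees can simultaneously carry $O(n)$ words each, from $r$ to their vertices or from their vertices to $r$.

*Proof.* Consider one tree, rooted at $r$. The root feeds in the list of (parent, child) pairs in preorder, one pair per round. A vertex $u$ that sees a pair $(u,c)$ records $c$ as a child. It forwards that pair to $c$, together with all following pairs before the next pair of the form $(u,c')$. After $O(n)$ rounds every vertex knows its parent and children. Broadcast or collection then takes $O(n)$ more rounds.

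Tag each message with the index of its tree. Running all trees together then costs only a constant factor. ∎

**Lemma 3 (exchange).** Suppose $r$ knows a connected spanning subgraph $H$ of $U$. Then in $O(n)$ rounds, simultaneously for all $v\ne r$, vertex $v$ can send $O(\lambda_H(r,v))$ words to $r$ and receive as many from $r$.

*Proof.* The leader computes the following locally. Give each $v\ne r$ exactly $\lambda_H(r,v)$ tokens. Assign edge-disjoint $v$–$r$ paths of $H$ to the tokens of $v$, one path per token. Each link then lies on fewer than $n$ token paths.

Take a closed walk that traverses each edge of a spanning tree of $H$ twice. Place the tokens of $v$ at the first visit to $v$. In this order, cut the tokens into *full groups* of exactly $n$ tokens and a final group of fewer than $n$. Each group spans a segment of the walk, and different segments share no step of the walk.

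Build a flow network with sink $r$ and the following unit-capacity arcs:

- an arc from a new source to a new node for each full group;
- an arc from each group node to every vertex owning a token of that group;
- both orientations of every link of $H$.

Send $1/n$ units along the path of every token in a full group. This is a feasible flow that saturates all source arcs, so an integral flow with the same property exists. It gives each full group a path from a vertex of its segment to $r$. Every link is on at most two of these paths.

For each full group, take a spanning tree of the union of its segment and its path. For the final group, take the spanning tree of $H$. Each tree contains $r$ and all owners of its at most $n$ tokens, and every link is in at most five trees.

Now apply Lemma 2, first to tell the owners which tree serves each token, and then to carry $O(1)$ words per token in each direction. ∎

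The next lemma is due to Peleg [18]. We include its proof.

**Lemma 4 (matroid upcast).** Suppose the elements of a matroid of rank $\rho$ are distributed among the vertices. Suppose each element takes $O(1)$ words, and every vertex can test the independence of any set of elements it knows. Then any given vertex $r$ can learn a basis in $O(n+\rho)$ rounds.

*Proof.* Use a BFS tree rooted at $r$. Each vertex greedily maintains a maximal independent subset of the elements it has seen. In every round it sends one unsent member of this set to its parent, if there is one. The root only pretends to send.

Let $g_v$ be the height of the subtree of $v$, and let $\rho_v$ be the rank of the elements initially in that subtree. We claim that $v$ has sent at least $\min(t,\rho_v)$ elements by the end of round $g_v+t$. We use induction on $g_v$, and then on $t$; the case $t=0$ is trivial.

Before round $g_v+t$, each child $c$ has sent at least $\min(t,\rho_c)$ elements, and these are independent. If some child has sent at least $t$ elements, then the set kept by $v$ has size at least $t$. Otherwise every child has sent a basis for its subtree, and the set kept by $v$ has size $\rho_v$. In both cases $v$ holds at least $\min(t,\rho_v)$ elements. It has already sent at least $\min(t-1,\rho_v)$, so the claim follows. Applying the claim to the root proves the lemma. ∎

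## 4. Decomposing the network

This section uses only $U$ and ignores the weights.

**Proposition 5.** In $O(n\log n)$ rounds one can deterministically select a vertex $r$ that knows the following:

1. a connected spanning subgraph $H$ of $U$;
2. a partition of $V\setminus\{r\}$ into *pieces* $Y$, each with $|Y|\le n/2$ and $U[Y]$ connected;
3. for each $v\ne r$, a subset $X_v$ of the piece containing $v$, such that
$$v\in X_v,\qquad \delta_U(X_v)\subseteq E(H),\qquad \partial_U(X_v)\le 2\lambda_H(r,v).$$

### 4.1 The invariant

We run stages $k=1,2,4,\dots,2^{L-1}$, each in $O(n)$ rounds. At the start of stage $k$, the current leader $r$ knows a graph $H$, a *core* $Z\subseteq V$, a partition of $V\setminus Z$ into pieces, a *center* $c_Y\in Y$ for each piece $Y$, and sets $X_v$ for $v\notin Z$. They satisfy the following.

- **(I1)** $H$ is a connected spanning subgraph of $U$ with at most $9kn$ links.
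- **(I2)** $r\in Z$, and $\lambda_H(z,z')\ge k$ for all $z,z'\in Z$.
- **(I3)** Each piece $Y$ has $|Y|\le n/2$ and $\delta_U(Y)\subseteq E(H)$. Moreover, $\partial_H(A)\ge\partial_H(Y)$ whenever $c_Y\in A\subseteq Y$.
- **(I4)** For each $v\notin Z$, the set $X_v$ contains $v$ and lies in the piece of $v$. It satisfies $\delta_U(X_v)\subseteq E(H)$ and $\partial_U(X_v)\le2\lambda_H(z,v)$ for all $z\in Z$. Any two of the sets $X_v$ are nested or disjoint.

For $k=1$, take any leader, let $H$ be a BFS tree, and let $Z=V$.

Adding links of $U$ to $H$ preserves (I2)–(I4). Indeed, cut sizes in $H$ can only grow, while $\partial_H(Y)=\partial_U(Y)$ stays fixed for each piece $Y$.

### 4.2 Step A: learn the small cuts

The leader broadcasts $Z$. Each core vertex reports $8k$ of its links, or all of them if it has fewer. By (I2) and Lemma 3, this takes $O(n)$ rounds. The leader adds the reported links to $H$.

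Call a core vertex *heavy* if its degree in $H$ is now at least $8k$. Partition the heavy vertices into *classes* by the relation $\lambda_H(u,v)\ge2k$. Let $N$ be the number of classes. The next claim uses that $U$ is simple, in the spirit of Kawarabayashi and Thorup [14].

**Claim 6.** $N\le n/(4k)$.

*Proof.* Assume $N\ge1$ and pick one representative from each class. Start with the single cell $V$. While a cell contains two representatives, split it along a cut of $H$ of size less than $2k$ that separates them. This ends with $N$ cells, each containing one representative, and with at most $2k(N-1)$ links between cells.

Now sum the degrees of the representatives. Since $H$ is simple, links to vertices in their own cells contribute at most $n$ in total. Each link between cells contributes at most $2$. Hence $8kN\le n+4kN$. ∎

The leader broadcasts the classes. Consider the multigraph whose nodes are the classes and whose edges are the links of $U$ joining heavy vertices of different classes. Each such link is held by its smaller endpoint.

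Apply Lemma 4 to the matroid of (F3) with $q=2k$. Its rank is at most $2kN\le n/2$, so the leader learns a basis $F$ in $O(n)$ rounds. It adds $F$ to $H$. Now $H$ has at most $9kn+8kn+n/2\le18kn$ links, which gives (I1) for $2k$.

**Claim 7.** If a link $uv$ of $U$ is not in $H$, then either $u$ and $v$ lie in the same piece, or $\lambda_H(u,v)\ge2k$.

*Proof.* Suppose $u$ and $v$ do not lie in the same piece. By (I3), both are in the core. Neither reported $uv$, so both are heavy. If they are in the same class, we are done.

Otherwise, partition $F$ into $2k$ forests on the classes. Since $F$ is a basis and $uv\notin F$, each of these forests connects the class of $u$ to the class of $v$. A cut of $H$ of size less than $2k$ splits no class. If it separated $u$ from $v$, it would contain a link of each of the $2k$ forests, which is impossible. ∎

### 4.3 Step B: shrink the core

This step is local to the leader. It computes a tree $\mathcal T$ and bags for $H$ and $Z$ as in (F2). Then, for each piece $Y$ in turn, it moves all of $Y$ into the bag containing $c_Y$.

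**Claim 8.** These moves preserve the property in (F2).

*Proof.* No core vertex moves. Consider one piece $Y$ and the cut defined by one edge of $\mathcal T$. Let $A$ be the side not containing $c_Y$. The move replaces $A$ by $A\setminus Y$.

Since $c_Y\in Y\setminus A$, (I3) gives $\partial_H(Y\setminus A)\ge\partial_H(Y)$. Then (F1) gives $\partial_H(A\setminus Y)\le\partial_H(A)$. So the cut is still a minimum cut between the same two core vertices. ∎

Choose a weighted centroid $r'$ of $\mathcal T$, that is, a node such that the bags of each component of $\mathcal T-r'$ contain at most $n/2$ vertices in total. Let $Z'$ be the set of nodes reachable from $r'$ in $\mathcal T$ along edges $zz'$ with $\lambda_H(z,z')\ge2k$. The new leader is $r'$ and the new core is $Z'$. By transitivity, (I2) holds for $2k$.

Each component of $\mathcal T-Z'$ is attached to $Z'$ by exactly one tree edge $cz$, where $z\in Z'$. This edge has $\lambda_H(c,z)<2k$. Make the union $Y'$ of the bags of the component a *new piece*, with center $c$. It absorbs the old pieces that it contains. Old pieces lying in bags of $Z'$ are kept. Together, the new and the kept pieces partition $V\setminus Z'$.

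We check (I3) for a new piece $Y'$.

- Its bags lie in one component of $\mathcal T-r'$, so $|Y'|\le n/2$.
- It splits no old piece, and $\partial_H(Y')=\lambda_H(c,z)<2k$. Claim 7 therefore gives $\delta_U(Y')\subseteq E(H)$.
- Every $A$ with $c\in A\subseteq Y'$ separates $c$ from $z$, so $\partial_H(A)\ge\lambda_H(c,z)=\partial_H(Y')$.

For $v\in Z\setminus Z'$, let $X_v$ be the new piece containing $v$. For every $z\in Z'$, the old invariant (I2) gives
$$\partial_U(X_v)<2k\le2\lambda_H(z,v).$$
For $v\notin Z$, keep the old set $X_v$. It remains valid because $Z'\subseteq Z$ and the piece of $v$ can only grow. Each old set lies inside an old piece, so it is contained in or disjoint from each new piece. Thus (I4) holds.

### 4.4 Step C: hand over

If $r'\ne r$, the old leader sends its state to $r'$. The graph $H$ takes $O(kn)$ words. The rest takes $O(n)$ words, because the sets $X_v$ are nested or disjoint and can be stored as a forest.

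Both $r$ and $r'$ are in the old core, so $r$ knows $k$ edge-disjoint $r$–$r'$ paths. Lemma 2, applied to these paths, completes the transfer in $O(n)$ rounds.

*Proof of Proposition 5.* The $L$ stages take $O(n\log n)$ rounds. Afterwards the invariant holds with $k=2^L\ge n$. Distinct vertices of a simple graph have edge connectivity at most $n-1$, so $Z=\{r\}$.

Everything except the connectivity of the pieces now follows from (I1), (I3) and (I4). Suppose $H[Y]$ is disconnected for some piece $Y$. Since $H$ is connected, each component of $H[Y]$ has a link of $H$ leaving $Y$. The component $A$ containing $c_Y$ then has $\partial_H(A)<\partial_H(Y)$, contradicting (I3). ∎

## 5. A distance preserver that the leader can learn

Fix the output of Proposition 5. Suppose APSP has been solved in $G[Y]$ for every piece $Y$, including first and last arcs.

A *portal* of $X_v$ is a vertex of $X_v$ incident to a link in $\delta_U(X_v)$. The leader knows the portals of $X_v$, and there are at most $2\lambda_H(r,v)$ of them. It sends this list to $v$.

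Each $v\neq r$, lying in piece $Y$, then reports the following arcs to the leader, with their weights:

- **(a)** all arcs between $v$ and $V\setminus X_v$, in either direction;
- **(b)** for each portal $p\ne v$ of $X_v$, the last arc of a shortest $p$–$v$ path in $G[Y]$ and the first arc of a shortest $v$–$p$ path in $G[Y]$, when these paths exist.

Vertex $v$ reports at most $4\partial_U(X_v)\le8\lambda_H(r,v)$ arcs. By Lemma 3, both transfers take $O(n)$ rounds.

Let $G'$ be the spanning subgraph of $G$ formed by the reported arcs. The leader knows $G'$. After one more round, every vertex knows which of its arcs are in $G'$.

Call an arc *crossing* if no piece contains both of its ends. Every crossing arc is reported under (a).

**Lemma 9.** If some shortest $s$–$t$ path of $G$ contains a crossing arc, then $d_{G'}(s,t)=d_G(s,t)$.

*Proof.* Clearly $d_{G'}\ge d_G$. For the other direction, use induction on $\mathrm{hop}(s,t)$. Let $P$ be a shortest $s$–$t$ path containing a crossing arc $e$. If $P$ consists of $e$ alone, we are done. Otherwise $e$ is not the last arc of $P$, or not the first. The definition of $G'$ is symmetric under reversing all arcs, so assume that $e$ is not the last arc.

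We first arrange that the last arc of $P$ lies in $G'$. If $t=r$, the last arc is crossing. If $t\ne r$ and the last arc starts outside $X_t$, it is reported under (a).

In the remaining case, let $P_0$ be the longest suffix of $P$ with all its vertices in $X_t$, and let $p\ne t$ be its first vertex. Let $Y$ be the piece containing $X_t$. The suffix $P_0$ lies in $G[Y]$, so it does not contain $e$. Hence $p$ has a predecessor on $P$. This predecessor is outside $X_t$, so $p$ is a portal of $X_t$.

Since $P_0$ is a shortest path of $G$, we have $d_{G[Y]}(p,t)=d_G(p,t)$. Replace $P_0$ by a shortest $p$–$t$ path of $G[Y]$ that ends with the arc reported by $t$ under (b). The result is a shortest walk, and hence a shortest path. It still contains $e$ before its last arc.

So we may assume that $P$ ends with an arc $(u,t)$ of $G'$ and that its $s$–$u$ prefix contains $e$. By induction, $d_{G'}(s,u)=d_G(s,u)$. Adding the arc $(u,t)$ gives $d_{G'}(s,t)\le d_G(s,t)$. ∎

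A path with at least one arc and no crossing arc lies inside one piece. Therefore
$$
d_G(s,t)=\begin{cases}\min\{d_{G'}(s,t),\,d_{G[Y]}(s,t)\}&\text{if $s$ and $t$ lie in the same piece $Y$,}\\ d_{G'}(s,t)&\text{otherwise.}\end{cases}\tag{1}
$$

## 6. APSP in a graph that one vertex knows

The leader can now compute all distances in $G'$. It cannot simply send them out, because there are $n^2$ of them and it may have few links. Instead it directs a distributed computation.

**Proposition 10.** Suppose $r$ knows a weighted spanning subgraph $G'$ of $G$, and every vertex knows its own arcs in $G'$. Then APSP in $G'$ can be solved deterministically in $O(n\log^2n)$ rounds on the network $U$.

Throughout this section, $d$, $\mathrm{hop}$ and all paths refer to $G'$. It suffices that each $v$ learns $d(a,v)$ for all $a$, since we can repeat the algorithm with all arcs reversed.

Each vertex $v$ holds an estimate $x_a(v)\ge d(a,v)$ for every source $a\in V$. Initially $x_a(a)=0$ and all other estimates are $\infty$. An estimate is *exact* if it equals $d(a,v)$. The leader always knows all estimates, because it can simulate the computation.

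**Lemma 11.** For any $S\subseteq V$ and any integer $1\le h\le n$ chosen by the leader, there is a deterministic procedure $\mathrm{Relax}(S,h)$ that takes
$$O(|S|h+nL+hL^3)$$
rounds. It never increases an estimate and keeps $x_a(v)\ge d(a,v)$. Moreover, it makes $x_a(v)$ exact whenever some $b\in S$ satisfies all of the following:

- $b$ lies on a shortest $a$–$v$ path;
- $x_a(b)$ is exact before the call;
- $\mathrm{hop}(b,v)\le h$.

We prove Lemma 11 in Sections 6.1–6.3. There, $x_a(b)$ always denotes the value before the call.

### 6.1 The procedure and its correctness

**Trees.** The leader broadcasts $S$ and $h$. For each $b\in S$ in turn, run $h$ rounds of Bellman–Ford from $b$. Each $v$ learns $d_h(b,v)$, the least length of a $b$–$v$ walk with at most $h$ arcs, and tells it to its neighbors.

If $v\ne b$ and $d_h(b,v)<\infty$, then $v$ looks for the smallest-numbered in-neighbor $u$ with
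$$d_h(b,u)+\ell(u,v)=d_h(b,v).$$
If there is one, $v$ chooses it as its parent and notifies it. Let $T_b$ be the tree of vertices whose chain of parents leads to $b$. Building all the trees takes $O(n+|S|h)$ rounds. They have two properties.

- **(T1)** The path in $T_b$ from $b$ to $v$ has length $d_h(b,v)$. In particular, its number of arcs, $\mathrm{depth}_b(v)$, is at most $h$.
- **(T2)** If $\mathrm{hop}(b,v)\le h$, then $v\in T_b$ and this tree path is a shortest path.

Property (T1) follows by summing the parent equations. For (T2), use induction on $\mathrm{hop}(b,v)$. We have $d_h(b,v)=d(b,v)$. If $v\ne b$, the predecessor of $v$ on a shortest path is an eligible parent. Every eligible parent $u$ satisfies $d(b,u)+\ell(u,v)=d(b,v)$, so $\mathrm{hop}(b,u)=\mathrm{hop}(b,v)-1$ and $u\in T_b$.

**Keys.** For a source $a$, a vertex $b\in S$ with $x_a(b)<\infty$, and $v\in T_b$, define
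$$K_a(b,v)=\bigl(x_a(b)+d_h(b,v),\ \mathrm{depth}_b(v),\ b\bigr).$$
Keys are compared lexicographically. The first entry is always at least $d(a,v)$.

**The run of source $a$.** The leader partitions $S$ into *batches* $R_0,\dots,R_L$, as specified in Section 6.2, and broadcasts the partition. Each $v$ keeps a threshold $\theta_a(v)$, initially larger than every key. The batches are processed in order, each for $h$ synchronous *steps*.

At the start of batch $j$, every $b\in R_j$ with $x_a(b)<\infty$ hands the message $(a,b,x_a(b))$ to itself. A vertex $v$ that gets this message *accepts* it if $K_a(b,v)<\theta_a(v)$, and otherwise drops it. An accepted message is forwarded in the next step to the children of $v$ in $T_b$.

Thresholds stay fixed during a batch. At the end of the batch, $\theta_a(v)$ becomes the smallest key that $v$ has accepted so far in this run, if there is one. After the last batch, $v$ lowers $x_a(v)$ to the first entry of its smallest accepted key, if that is an improvement.

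**Correctness, for any choice of batches.** Estimates never increase, and they remain upper bounds. Suppose the three conditions of Lemma 11 hold for $(a,v)$. By (T2), some key at $v$ has first entry $d(a,v)$.

Let $b$ now denote the vertex minimizing $K_a(b,v)$ over all defined keys at $v$. Its key also has first entry $d(a,v)$. We claim that $b$ has the smallest key at every vertex $u$ on the path in $T_b$ from $b$ to $v$.

Suppose instead that $K_a(b',u)<K_a(b,u)$. Let $P$ be the walk that follows $T_{b'}$ from $b'$ to $u$ and then follows $T_b$ from $u$ to $v$. Write $|P|$ for its number of arcs. Appending the same suffix preserves the order of keys, so
$$\bigl(x_a(b')+\ell(P),\ |P|,\ b'\bigr)<K_a(b,v).\tag{2}$$
The first entry on the right is $d(a,v)$, while
$$x_a(b')+\ell(P)\ge x_a(b')+d(b',v)\ge d(a,v).$$
So both inequalities in the last display are equalities, and $P$ is a shortest path. Comparing second entries in (2) gives $|P|\le\mathrm{depth}_b(v)\le h$. By (T2), the left side of (2) equals $K_a(b',v)$. This contradicts the choice of $b$ and proves the claim.

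Different members of $S$ have different keys. Hence the message of $b$ is accepted along its whole path to $v$, and $x_a(v)$ becomes exact.

### 6.2 Choosing the batches

**Claim 12.** The leader can compute batches in polynomial time such that every vertex accepts $O(L)$ messages in the run of each source.

*Proof.* The leader chooses $R_0,R_1,\dots,R_L$ in order, simulating all runs as it goes. Consider the moment before batch $j$. For each pair $(a,v)$, define:

- $c_{a,v}$, the number of messages that $v$ has accepted so far in the run of $a$;
- $A_{a,v}$, the set of $b\in S$ not yet assigned to a batch for which $K_a(b,v)$ is defined and $K_a(b,u)<\theta_a(u)$ at every $u$ on the path in $T_b$ from $b$ to $v$.

Put $p_j=2^{j-L}$ and
$$\Phi_j=\sum_{a,v}(5/4)^{c_{a,v}}\,(1+p_j/4)^{|A_{a,v}|}.$$
Define $\Phi_{L+1}$ in the same way after the last batch. Since $p_0\le1/n$, we have $\Phi_0\le e^{1/4}n^2\le2n^2$.

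Thresholds are fixed during a batch, so batch $j$ increases $c_{a,v}$ by exactly $|R_j\cap A_{a,v}|$.

Sort $A_{a,v}$ by increasing key at $v$. Let $J_{a,v}$ be the number of elements before the first member of $R_j$, with $J_{a,v}=|A_{a,v}|$ if there is no such member. Thresholds only decrease, so $A_{a,v}$ gains no elements. If there is a first member of $R_j$, its key becomes the new threshold at $v$. In either case, the new set $A_{a,v}$ has at most $J_{a,v}$ elements. Therefore
$$\Phi_{j+1}\le\sum_{a,v}(5/4)^{c_{a,v}}\,(5/4)^{|R_j\cap A_{a,v}|}\,(1+p_j/2)^{J_{a,v}},\tag{3}$$
where $c_{a,v}$ and $A_{a,v}$ on the right are taken before batch $j$.

For the analysis, put each unassigned member of $S$ into $R_j$ independently with probability $p=p_j$. Fix $(a,v)$, drop the subscripts, and let $s=|A|$. Conditioning on $J$ gives
$$
\begin{aligned}
\mathbb E\Bigl[(5/4)^{|R_j\cap A|}(1+p/2)^{J}\Bigr]
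&=\sum_{i=0}^{s-1}\bigl[(1-p)(1+p/2)\bigr]^i\,\frac{5p}{4}\,(1+p/4)^{s-i-1}+\bigl[(1-p)(1+p/2)\bigr]^s\\
&\le(1+p/4)^s\Bigl(\frac{5p}{4}\sum_{i\ge0}(1-p/2)^i+1\Bigr)\\
&=\frac72\,(1+p/4)^s.
\end{aligned}
$$
Here we used $(1-p)(1+p/2)\le1-p/2$. So the right side of (3) has expectation at most $4\Phi_j$.

The leader decides the membership of the elements in $R_j$ one at a time, never increasing the conditional expectation of the right side of (3). Each conditional expectation is computed in polynomial time by conditioning on $J$ as above. This gives a batch with $\Phi_{j+1}\le4\Phi_j$. Since $p_L=1$, the last batch consists of all remaining elements.

At the end, for all $a$ and $v$,
$$(5/4)^{c_{a,v}}\le\Phi_{L+1}\le2n^2\,4^{L+1}.$$
Thus $c_{a,v}=O(L)$. ∎

### 6.3 Scheduling the runs

Each run has $M=(L+1)h$ steps, and different runs do not interact. By Claim 12, there is a number $C=O(L)$, with $C\ge 1$, such that every vertex forwards at most $C$ messages in each run. A message forwarded to several children counts once, since it uses each link at most once. The leader knows the step at which each forwarding happens.

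Let $Q=\lceil n/L\rceil$. The leader assigns to each run a starting delay in $\{0,\dots,Q-1\}$, one run at a time. Let $\mathrm{load}(v,t)$ be the number of messages that $v$ forwards in step $t$ of the combined execution of the runs assigned so far. Put
$$\Psi=\sum_{v\in V}\ \sum_{t=1}^{M+Q}2^{\mathrm{load}(v,t)/C}.$$
Initially $\Psi=n(M+Q)$.

Suppose the next run gets a uniformly random delay. Its contribution $z$ to a fixed $\mathrm{load}(v,t)$ satisfies $0\le z\le C$ and $\mathbb E[z]\le C/Q$. Since $2^y\le1+y$ for $0\le y\le1$,
$$\mathbb E\bigl[2^{z/C}\bigr]\le1+1/Q.$$
So some delay multiplies $\Psi$ by at most $1+1/Q$. The leader finds it by trying all $Q$ values.

After all $n$ runs have been assigned,
$$\Psi\le n(M+Q)\,e^{n/Q}\le n(M+Q)\,e^{L}=n^{O(1)}.$$
Every load is therefore at most $C\log_2\Psi=O(L^2)$.

The leader broadcasts the delays and this bound on the load, in $O(n)$ rounds. The network then carries out each step of the combined execution in $O(L^2)$ rounds. This takes
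$$O\bigl((M+Q)L^2\bigr)=O(hL^3+nL)$$
rounds. Together with the construction of the trees, this proves Lemma 11. ∎

### 6.4 Proof of Proposition 10

Let $m\ge0$ be the largest integer with $2^m\le n/L$. Put $S_0=V$.

For $1\le i\le m$, the leader fixes one shortest path for every pair $(u,v)$ with $\mathrm{hop}(u,v)=2^i$. It greedily computes a set $S_i$ that meets all these paths. At each greedy step, some vertex lies on at least a $2^i/n$ fraction of the paths not yet met. There are at most $n^2$ paths, so
$$|S_i|=O(nL/2^i).$$
This also holds for $i=0$. In particular, $|S_m|=O(L^2)$.

The algorithm is as follows.

1. For $i=0,\dots,m-1$, run $\mathrm{Relax}(S_i,2^{i+1})$.
2. The leader broadcasts $d(u,b)$ and $d(b,u)$ for all $u\in V$ and $b\in S_m$.
3. For each source $a$, vertex $t$ outputs the smaller of $x_a(t)$ and $\min_{b\in S_m}\bigl(d(a,b)+d(b,t)\bigr)$.

**Correctness.** No output is below $d(a,t)$, so assume $d(a,t)<\infty$. We claim that after $i$ calls, for $0\le i\le m$, one of the following holds:

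- $x_a(t)$ is exact; or
- some $b\in S_i$ lies on a shortest $a$–$t$ path, and $x_a(b)$ is exact.

For $i=0$, take $b=a$. Exact estimates stay exact, so for the inductive step suppose that the second alternative holds for some $i<m$. If $\mathrm{hop}(b,t)\le2^{i+1}$, the next call makes $x_a(t)$ exact.

Otherwise, let $u$ be the vertex $2^{i+1}$ arcs after $b$ on the shortest $a$–$t$ path. Some shortest $b$–$u$ path contains a vertex $b'\in S_{i+1}$. Substituting this path for the $b$–$u$ segment gives a shortest $a$–$t$ path through $b$ and then $b'$, with $\mathrm{hop}(b,b')\le2^{i+1}$. The next call makes $x_a(b')$ exact. This proves the claim.

For $i=m$, either alternative shows that $t$ outputs $d(a,t)$.

**Cost.** By Lemma 11, the number of rounds is
$$\sum_{i=0}^{m-1}O(nL+2^iL^3)+O(n+n|S_m|)=O(nL^2),$$
because $m\le L$ and $2^m\le n/L$. Every finite estimate is the length of a walk with at most $\sum_{i<m}2^{i+1}=O(n)$ arcs, so it fits in $O(1)$ words. ∎

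## 7. Proof of Theorem 1

If $n=1$, there is nothing to do. Otherwise run the following steps.

1. Apply Proposition 5 and broadcast the partition into pieces. This takes $O(n\log n)$ rounds.
2. Recursively solve APSP, with first and last arcs, in $G[Y]$ for all pieces $Y$. The networks $U[Y]$ are connected and vertex-disjoint, so the calls run in parallel. Each has at most $n/2$ vertices.
3. Collect $G'$ at the leader as in Section 5. This takes $O(n)$ rounds.
4. Solve APSP in $G'$ by Proposition 10. This takes $O(n\log^2n)$ rounds.
5. Each vertex computes its distances in both directions by (1). It then finds its first and last arcs in $O(n)$ rounds.

Every step has a round bound depending only on $n$, so all vertices know when the next step starts. Recursive calls keep the word size of the original network.

Let $T(n)$ be the resulting round bound for networks with at most $n$ vertices. Then
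$$T(n)\le T(\lfloor n/2\rfloor)+O(n\log^2n),$$
and hence $T(n)=O(n\log^2n)$.

The local computations are maximum flows, Gomory–Hu trees, matroid independence tests, shortest paths, and the greedy choices of Section 6. All are deterministic and take polynomially many operations. They use weights only through additions and comparisons. ∎

Two questions remain open: whether $O(n)$ rounds suffice, and whether a deterministic near-linear bound holds when each vertex must send the same message over all its links.
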